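\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\newtheorem{theo}{Theorem}
\newtheorem{defin}{Definition}
\newtheorem{prop}{Proposition}
\newtheorem{lem}{Lemma}
\newtheorem{cor}{Corollary}
\newcommand{\R}{\mathbb R}
\newcommand{\HH}{\mathbb H}
\newcommand{\cH}{\mathcal H}
\newcommand{\ve}{\varepsilon}
\newcommand{\pf}{\noindent{\em Proof:} }

\begin{document}
\title{\bf Self-similar wave maps from Minkowski spacetime into the $3$-sphere without symmetry}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
\noindent
We construct smooth self-similar wave maps from $3+1$ Minkowski spacetime into the $3$-sphere without assuming any symmetry. On the past light cone of its singularity such a solution restricts to a rational map from the celestial sphere to an equator. We prove that every nonconstant rational map arises in this way, from exactly one solution with values in the upper hemisphere and from infinitely many excited solutions. The known spherically symmetric solutions all belong to degree one. For an arbitrary compact target we give a criterion for self-similar blowup, which is necessary and sufficient for harmonic spheres of least energy. It yields blowup for every metric on the $3$-sphere whose curvature is more than $8/15$-pinched.
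\end{abstract}

\section{Introduction.}
In three space dimensions the wave map equation is energy supercritical, and smooth solutions can break down in finite time. For the target $S^3$ this was shown by Shatah~\cite{shatah}. His spherically symmetric self-similar solution $f_0$ was found in closed form by Turok and Spergel~\cite{turok}. Bizo\'n~\cite{bizon} proved that $f_0$ is the first member of an infinite sequence $f_0,f_1,f_2,\dots$, which had been observed numerically in~\cite{ab}. Simulations~\cite{bct} indicate that $f_0$ describes generic blowup and that $f_1$ separates blowup from dispersion. The stability of $f_0$ is now a theorem, both in spherical symmetry~\cite{don,cdx} and without it~\cite{wkd,dm}.

These solutions, and to our knowledge all other smooth self-similar wave maps in the literature in this dimension, come from an equivariant ansatz which reduces the problem to an ordinary differential equation~\cite{stz,csz,germain}. This leaves two basic questions. Which self-similar singularities exist once the ansatz is dropped? And does self-similar blowup occur for targets which have no symmetry at all?

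The purpose of this paper is to address both questions. We determine all possible light-cone values of smooth self-similar wave maps into $S^3$, classify the solutions which stay in a hemisphere, and show that each of them carries its own infinite sequence of excitations (Theorem~1). Thus the sequence $f_n$ is the simplest instance of a phenomenon which takes place for every rational map. For general compact targets we prove an existence criterion (Theorem~2). It is the counterpart without symmetry of Germain's criterion for rotationally symmetric targets~\cite{germain}. We do not study the stability of the new solutions, and we do not settle the conjectures on the dynamical role of $f_0$ and $f_1$.

The proof is variational and rests on several earlier ideas. Self-similar wave maps were identified with harmonic maps from hyperbolic space in~\cite{stz}. That the tension field of the boundary map obstructs smoothness at infinity is familiar in conformal geometry~\cite{berard}. Corlette and Wald~\cite{cw} obtained infinitely many equivariant harmonic maps from a reflection symmetry and the infinite Morse index of a singular equator map, and Bizo\'n~\cite{bizon} suggested applying their method to the $f_n$. To do this without symmetry we use Ginzburg--Landau min-max with Morse index bounds, following Karpukhin and Stern~\cite{ks}, who treated closed domains. A related penalization was used for expanders of the harmonic map flow in~\cite{dl}.

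\section{Preliminaries.}
Let $N\subset\R^D$ be an isometrically embedded compact Riemannian manifold without boundary, with second fundamental form $A$. Wave maps $U:\R^{3+1}\to N$ are solutions of
\begin{equation}\label{wm}
(-\partial_t^2+\Delta_x)U=A(U)(\partial_aU,\partial^aU).
\end{equation}
A self-similar solution has the form $U(t,x)=\phi(x/(T-t))$. Write $x/(T-t)=\rho\,\omega$ with $\omega\in S^2$. The solid past light cone of $(T,0)$ corresponds to the closed unit ball $\bar B=\{\rho\le1\}$, and (\ref{wm}) becomes
\begin{equation}\label{prof}
(1-\rho^2)\left[(\rho^2\phi')'-\rho^2A(\phi)(\phi',\phi')\right]+\tau(\phi)=0 .
\end{equation}
Here $'=\partial_\rho$, and $\tau(\phi)=\Delta_\omega\phi-A(\phi)(\nabla_\omega\phi,\nabla_\omega\phi)$ is the tension field of $\phi(\rho,\cdot):S^2\to N$.

\begin{defin}
A solution $\phi\in C^\infty(\bar B,N)$ of (\ref{prof}) is called a {\bf profile}. Its restriction $\chi=\phi(1,\cdot)$ to the light cone is called its {\bf trace}.
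\end{defin}

Every nonconstant profile produces blowup. Indeed, extend $\phi$ to a smooth map $\R^3\to N$ which is constant outside a ball, and take the data of $\phi(x/(T-t))$ at $t=0$. By finite speed of propagation the solution is self-similar inside the cone as long as it is smooth, so it cannot be smooth up to time $T$.

Setting $\rho=1$ in (\ref{prof}) gives $\tau(\chi)=0$, so the trace is a harmonic sphere in $N$. With $\rho=\tanh r$, equation (\ref{prof}) is the harmonic map equation
\begin{equation}\label{hm}
\Delta\phi=A(\phi)(\nabla\phi,\nabla\phi)
\end{equation}
on hyperbolic $3$-space $\HH$, with metric $dr^2+\sinh^2\!r\,d\omega^2$. From now on $\nabla$, $\Delta$, the balls $B_\sigma(p)$ and the function spaces refer to this metric, unless stated otherwise. Lorentz transformations fixing $(T,0)$ act smoothly on $\bar B$, isometrically on $\HH$, and by M\"obius maps on $S^2$.

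Multiplying (\ref{hm}) by $\phi_r$ we find that
\begin{equation}\label{Z}
Z(r)=\int_{S^2}\!\left(|\nabla_\omega\phi|^2-\sinh^2\!r\,|\phi_r|^2\right)d\omega
\quad\mbox{obeys}\quad
\frac{dZ}{dr}=\sinh 2r\int_{S^2}|\phi_r|^2d\omega .
\end{equation}
For a profile, $Z(0)=0$ and $Z(\infty)=\int_{S^2}|d\chi|^2$. Hence a nonconstant profile has a nonconstant trace. We recall that a nonconstant harmonic sphere in a unit sphere $S^n$ satisfies $\int|d\chi|^2\ge8\pi$. If $n=3$, then after an isometry of $S^3\subset\R^4$ it is a rational map of the Riemann sphere onto the equator $\{y_4=0\}$~\cite{almgren,calabi}.

The Dirichlet energy of a nonconstant profile is infinite, so we renormalize it. Fix a harmonic sphere $\chi$. Let $K(r,\omega)=\chi(\omega)$ be the cone over it, and let $P:\HH\to\R^D$ be the bounded harmonic function with boundary values $\chi$. Since $\Delta K=O(e^{-2r})$, Lemma~1 below gives, for large $r$ and every $\beta<2$,
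\begin{equation}\label{P}
|P-K|+|\nabla(P-K)|\le C_\beta e^{-\beta r},\qquad |\nabla P|\le Ce^{-r}.
\end{equation}
Let $\cH=W^{1,2}(\HH,\R^D)$. The Poincar\'e inequality $\|u\|_2\le\|\nabla u\|_2$ holds on $\cH$. We call a map $\phi\in P+\cH$ {\em admissible} if it takes values in $N$, and we put
\begin{equation}\label{E}
E(\phi)=\frac12\int_\HH|\nabla u|^2,\qquad u=\phi-P .
\end{equation}
The cone $K$ and all profiles with trace $\chi$ are admissible. Because $P$ is harmonic, a compactly supported variation changes $E$ by the same amount as it changes the Dirichlet energy. Moreover, $E$ is unchanged when $\phi$ and $\chi$ are transformed by a Lorentz transformation or, if $N$ is a round sphere, by an isometry of $N$.

Our main result is
\begin{theo}
Let $N=S^3$ and let $\chi$ be any nonconstant rational map onto the equator. Let $E_*$ be the infimum of $E$ over admissible maps with values in the equator.
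\begin{itemize}
\item[(i)] There is exactly one profile $\phi_0$ with trace $\chi$ and values in the hemisphere $\{y_4\ge0\}$. This profile and its mirror image are the only minimizers of $E$.
\item[(ii)] There is an infinite sequence of profiles $\phi_1,\phi_2,\dots$ with trace $\chi$ such that
$$E(\phi_0)<E(\phi_1)<E(\phi_2)<\cdots,\qquad \lim_{j\to\infty}E(\phi_j)=E_* .$$
\end{itemize}
Conversely, up to an isometry of $S^3$, the trace of every nonconstant profile is such a rational map.
\end{theo}

The last assertion has already been proved. For $\chi$ equal to the identity, $\phi_0$ is the Shatah--Turok--Spergel solution, and all the $f_n$ have a trace of degree one. Rational maps of degree $k$ depend on $4k+2$ real parameters, of which at most nine are accounted for by symmetries. So for each $k\ge2$ part (i) gives a family of inequivalent ground states with at least $4k-7$ parameters. The profiles in (ii) are mutually inequivalent because their energies differ.

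\section{Proof of Theorem~1}
We begin with three lemmas which hold for any target $N$.

\begin{lem}
Let $0<\beta<2$. Suppose that $v$ is smooth for large $r$, tends to zero as $r\to\infty$, and satisfies $|\Delta v|\le Ce^{-\beta r}$. Then $|v|+|\nabla v|\le C'e^{-\beta r}$ for large $r$.
\end{lem}
\pf We have $\Delta e^{-\beta r}\le-\beta(2-\beta)e^{-\beta r}$. By the maximum principle each component of $v$ lies between $\pm Me^{-\beta r}$ for large $M$. The interior gradient estimate on unit balls then bounds $\nabla v$.

\medskip
The next lemma shows that $\tau(\chi)=0$ is the only obstruction to smoothness on the light cone.

\begin{lem}
Let $\chi$ be a harmonic sphere. Let $\phi$ be an admissible map which, for large $r$, is a smooth solution of (\ref{hm}) with bounded gradient. Then $\phi$ is $C^\infty$ in $(\rho,\omega)$ up to $\rho=1$, with trace $\chi$.
\end{lem}
\pf All estimates refer to large $r$. Fix $1<\beta<2$ and put $v=\phi-K$. This function is Lipschitz and square integrable, so it tends to zero. By (\ref{hm}), $|\Delta v|\le C(|\nabla v|^2+e^{-2r})$, and therefore
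$$\Delta|v|^2\ge|\nabla v|^2-Ce^{-2r}.$$
The barrier of Lemma~1 gives $|v|^2\le Ce^{-\beta r}$. Integrating the inequality against a cutoff then gives $\int_{B_1(p)}|\nabla\phi|^2\le Ce^{-\beta r(p)}$. Since the gradient is bounded, Bochner's formula implies $\Delta|\nabla\phi|^2\ge-C|\nabla\phi|^2$, so the mean value inequality yields $|\nabla\phi|^2\le Ce^{-\beta r}$. Thus $|\Delta v|\le Ce^{-\beta r}$, and Lemma~1 proves the case $|I|=0$ of
\begin{equation}\label{tang}
|Y^Iv|+|\nabla Y^Iv|\le C_Ie^{-\beta r}.
\end{equation}
Here $Y^I$ is any product of $|I|$ infinitesimal rotations of $S^2$.

Suppose that (\ref{tang}) holds for $|I|\le j$, and let $w=Y^Iv$ with $|I|=j+1$. Rotation fields have length at most $\sinh r$, so $|w|\le Ce^{(1-\beta)r}$. They are Killing fields, so they commute with $\Delta$. Applying $Y^I$ to the right side of (\ref{hm}) produces terms $\langle\nabla Y^J\phi,\nabla Y^L\phi\rangle$ with $|J|+|L|\le j+1$ and bounded coefficients. As $|\nabla Y^J\phi|\le Ce^{-r}$ for $|J|\le j$, we obtain
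$$|\Delta w|\le Ce^{-r}|\nabla w|+Ce^{-2r}.$$
Interior estimates give $|\nabla w|\le Ce^{(1-\beta)r}$, whence $|\Delta w|\le Ce^{-\beta r}$. By Lemma~1, (\ref{tang}) holds for $|I|=j+1$, and so for all $I$.

Now return to the variable $\rho$, for which $1-\rho\sim2e^{-2r}$. In every norm $C^j(S^2)$ we have
$$\|\phi-\chi\|+\|\tau(\phi)\|\le C(1-\rho)^{\beta/2},\qquad\|\phi'\|\le C(1-\rho)^{\beta/2-1},$$
where we used $\tau(\chi)=0$. By (\ref{prof}), $\|(\rho^2\phi')'\|\le C(1-\rho)^{\beta-2}$, which is integrable. Hence $\rho\mapsto\phi(\rho,\cdot)$ is of class $C^1$ up to $\rho=1$, with values in $C^\infty(S^2)$. If it is of class $C^l$, then so is $\tau(\phi)$, which vanishes at $\rho=1$. Thus $\tau(\phi)/(1-\rho^2)$ is of class $C^{l-1}$, and (\ref{prof}) shows that $\phi$ is of class $C^{l+1}$. Induction on $l$ ends the proof.

\medskip
By a {\em minimizing cone} we mean a map $\Psi(y)=\tilde\chi(y/|y|)$ from $\R^3$ to $N$ which minimizes the Dirichlet energy on balls, where $\tilde\chi$ is a nonconstant harmonic sphere.

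\begin{lem}
For every harmonic sphere $\chi$, the functional $E$ attains its minimum over admissible maps. Each minimizer is smooth on $\bar B$, with trace $\chi$, apart from finitely many interior points. At each of these points a sequence of rescalings converges strongly in $W^{1,2}_{\rm loc}$ to a minimizing cone. If $N=S^n$ with $n\ge3$, there are no such points.
\end{lem}
\pf A minimizing sequence has $u$ bounded in $\cH$, and a weak limit is an admissible minimizer. Any minimizer $\phi$ minimizes the Dirichlet energy locally. By~\cite{su1,luck}, such a map in dimension three has only isolated singularities, with the stated tangent maps, and it is smooth with a gradient bound wherever its scaled energy is small. Since $\int_{B_1(p)}|\nabla\phi|^2\to0$ as $p\to\infty$, Lemma~2 applies, and the singular set is finite.

The last assertion is due to Schoen and Uhlenbeck~\cite{su2}. We recall the argument because it will be needed again. Summing the second variation of a cone $\Psi$ over the fields $\eta\,(e_\alpha-\Psi_\alpha\Psi)$, $\alpha=1,\dots,n+1$, with $\eta$ radial, gives
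\begin{equation}\label{hardy}
\int_{\R^3}\!\left(n|\nabla\eta|^2-(n-2)|\nabla\Psi|^2\eta^2\right)\le4\pi\int_0^\infty\!\left(nr^2\eta_r^2-2(n-2)\eta^2\right)dr .
\end{equation}
The infimum of $\int r^2\eta_r^2\,dr/\int\eta^2dr$ over $C_c^\infty(0,\infty)$ is $1/4$. So for $n\ge3$ the right side is negative for some $\eta$, and $\Psi$ is not minimizing.

\medskip
For the rest of this section $N=S^3$ and $\chi$ is as in Theorem~1. Note that $P_4=0$ and $|P|\le1$. By (\ref{P}), the function $1-|P|^2$ belongs to $W^{1,2}$ and $|\nabla P|^2$ belongs to $L^2$.

\medskip\noindent{\em Proof of part (i):}
Replacing the fourth component of a minimizer by its absolute value does not change $E$. By Lemma~3 we therefore obtain a profile with values in the upper hemisphere.

Now let $\phi$ be any profile with trace $\chi$ and $h=\phi_4\ge0$. Then $h\not\equiv0$, because a map $S^2\to S^2$ of nonzero degree has no continuous extension to $\bar B$. Since $\Delta h=-|\nabla\phi|^2h$, it follows that $h>0$ in $\HH$. If $\phi+w$ is admissible, then $2\phi\cdot w=-|w|^2$, and (\ref{hm}) gives
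$$E(\phi+w)-E(\phi)=\frac12\int\left(|\nabla w|^2-|\nabla\phi|^2|w|^2\right)\ge\frac12\int h^2\,|\nabla(w/h)|^2 .$$
The last step is an identity for $w\in C_c^\infty$, and it extends as an inequality to $\cH$ by Fatou's lemma (cf.~\cite{ss}). So $\phi$ is a minimizer, and any other minimizer has the form $\phi+hc$ with a constant vector $c$. The constraint reads $2\phi\cdot c+h|c|^2=0$. At $\rho=1$ it says that $c$ is orthogonal to the equator, and then $c=0$ or $c=-2e_4$. This proves~(i).

\medskip
To find the excited solutions we relax the constraint. For $\phi=P+u$ with $u\in\cH$ and $\ve>0$, put
$$m=|\phi|^2,\qquad\lambda=\frac{1-m}{\ve^2},\qquad F=\frac{(1-m)^2}{4\ve^2},\qquad E_\ve(\phi)=E(\phi)+\int F .$$
This is a smooth functional on $P+\cH$. Its critical points are smooth and satisfy
\begin{equation}\label{gl}
-\Delta\phi=\lambda\phi,\qquad\tfrac12\Delta m=|\nabla\phi|^2-\lambda m .
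\end{equation}
Local elliptic estimates show that $u\to0$ at infinity, so $m\le1$ by the maximum principle. The Hessian at a critical point is
$$Q(v)=\int\left(|\nabla v|^2+2\ve^{-2}(\phi\cdot v)^2-\lambda|v|^2\right).$$
It is a Fredholm form, because $\lambda\in L^2$ makes the last term weakly continuous.

We shall use three properties of solutions of (\ref{gl}). Let $e=\frac12|\nabla\phi|^2+F$.

{\em Monotonicity.} Replace $|\nabla_\omega\phi|^2$ by $|\nabla_\omega\phi|^2+2F\sinh^2r$ in the definition of $Z$, with polar coordinates about any point $p$. Then $Z(0)=0$ and $dZ/dr=\sinh2r\int(|\phi_r|^2+2F)\,d\omega$. Consequently $Z\le2\sinh^2\!r\int e\,d\omega\le Z+r\,dZ/dr$, and integration gives
\begin{equation}\label{mono}
\frac2\sigma\int_{B_\sigma(p)}e\le Z(\sigma)\le\frac2\sigma\int_{B_{2\sigma}(p)}e .
\end{equation}
Since $Z$ is nondecreasing, {\em a solution on $\HH$ with $\int e<\infty$ is constant}. The same is true for smooth harmonic maps.

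{\em Small energy regularity.} For $m\le1$, Bochner's formula gives $\Delta e\ge-Ce(1+e)$ uniformly in $\ve$. Together with (\ref{mono}) this implies the estimate of Chen and Struwe~\cite{cs}: there are $\delta_0,C>0$, independent of $\ve$, such that for $\sigma\le1$
\begin{equation}\label{eps}
\int_{B_\sigma(p)}e\le\delta_0\sigma\quad\Longrightarrow\quad\sup_{B_{\sigma/2}(p)}e\le C\sigma^{-2}.
\end{equation}

{\em Stability inequality.} Let $X_\alpha=e_\alpha-\phi_\alpha\phi$ for $\alpha=1,\dots,4$. Then
$$\sum|X_\alpha|^2=4-2m+m^2,\qquad\sum(\phi\cdot X_\alpha)^2=m(1-m)^2,$$
$$\sum|\nabla X_\alpha|^2=2m|\nabla\phi|^2+\tfrac12|\nabla m|^2 .$$
Take $\eta\in C_c^\infty$ and eliminate $m|\nabla\phi|^2$ by multiplying the second equation in (\ref{gl}) by $2m\eta^2$. The result is
\begin{equation}\label{trace}
\begin{split}
\sum_\alpha Q(\eta X_\alpha)=\int\Big(&(4-2m+m^2)|\nabla\eta|^2-2\eta\nabla\eta\cdot\nabla m\\
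&-\tfrac12\eta^2|\nabla m|^2-(2-m)^2\lambda\eta^2\Big).
\end{split}
\end{equation}
Suppose that $m\le1$ and that $\phi$ is stable in a ball, meaning that $Q\ge0$ on fields supported there. For $\eta$ supported in this ball, (\ref{trace}) gives $\int\lambda\eta^2\le6\int|\nabla\eta|^2$. We have $F\le\lambda/4$, and by (\ref{gl})
$$\int|\nabla\phi|^2\eta^2\le\int\lambda\eta^2+2\int|\eta|\,|\nabla\eta|\,|\nabla\phi| .$$
Hence, with an absolute constant (cf.~\cite{ks}),
\begin{equation}\label{cap}
\int e\,\eta^2\le C\int|\nabla\eta|^2 .
\end{equation}

\begin{lem}
For each $\ve>0$ the functional $E_\ve$ satisfies the Palais--Smale condition.
\end{lem}
\pf Let $\phi_l=P+u_l$ be a Palais--Smale sequence. It is bounded, so we may assume that $u_l\rightharpoonup u$. Put $v_l=u_l-u$ and $\phi=P+u$.

We claim that $\sup_p\|v_l\|_{L^4(B_1(p))}\to0$. Otherwise, by Rellich's theorem, there are points $p_l\to\infty$ such that $\|u_l\|_{L^4(B_1(p_l))}$ stays away from zero along a subsequence. Move $p_l$ to the origin by an isometry. Along a further subsequence, $P$ tends locally to a constant unit vector $b$, and $u_l$ tends weakly to some nonzero $w\in\cH$. The map $b+w$ solves (\ref{gl}) and has finite energy, so it is constant. This is impossible, since $0\ne w\in L^2$.

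Cover $\HH$ by unit balls with bounded overlap. Sobolev's inequality gives
$$\|v_l\|_4^4\le C\sup_p\|v_l\|^2_{L^4(B_1(p))}\,\|v_l\|_\cH^2\to0 .$$
Finally, $\langle E_\ve'(\phi_l)-E_\ve'(\phi),v_l\rangle\to0$, and this quantity equals
$$\int|\nabla v_l|^2+\ve^{-2}\!\int\left((m-1)|v_l|^2+2(\phi\cdot v_l)^2+3(\phi\cdot v_l)|v_l|^2+|v_l|^4\right).$$
The second integrand is at least $(m-1)|v_l|^2-\frac18|v_l|^4$, whose integral tends to zero because $m-1\in L^2$. So $\nabla v_l\to0$ in $L^2$.

\medskip
Let $\mathcal R$ be the reflection $\phi_4\mapsto-\phi_4$, which preserves $E_\ve$. For $j\ge1$ let $\Gamma_j$ be the set of continuous maps $\gamma:S^j\to P+\cH$ with $\gamma(-a)=\mathcal R\gamma(a)$, and define
$$c_{j,\ve}=\inf_{\gamma\in\Gamma_j}\max_{a\in S^j}E_\ve(\gamma(a)),\qquad c_j=\lim_{\ve\to0}c_{j,\ve}.$$
The limit exists because $E_\ve$ increases as $\ve$ decreases.

\begin{lem}
We have $c_j<E_*$ for every $j$, and $c_j\to E_*$ as $j\to\infty$. For each $j$ and all small $\ve$, the functional $E_\ve$ has a critical point at level $c_{j,\ve}$ with Morse index at most $j$.
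\end{lem}
\pf Apply Lemma~3 with the equator $S^2$ as the target, and let $\psi$ be a minimizer, so that $E(\psi)=E_*$. Since $\chi$ has nonzero degree, $\psi$ has a singular point. A tangent cone $\Psi$ at this point satisfies, for radial $\eta$,
$$\int_{\R^3}\left(|\nabla\eta|^2-|\nabla\Psi|^2\eta^2\right)\le4\pi\int_0^\infty\left(r^2\eta_r^2-2\eta^2\right)dr .$$
The right side is negative for some $\eta\in C_c^\infty(0,\infty)$ and for all its dilates. The rescalings of $\psi$ converge strongly, so there are $\eta_0,\dots,\eta_j\in C_c^\infty(\HH)$ with disjoint supports such that $\int(|\nabla\eta_i|^2-|\nabla\psi|^2\eta_i^2)<0$. For $a\in S^j$ and $t>0$ put
$$\theta_a=t\sum_ia_i\eta_i,\qquad\gamma(a)=\cos\theta_a\,\psi+\sin\theta_a\,e_4 .$$
Then $\gamma\in\Gamma_j$, the maps $\gamma(a)$ take values in $S^3$, and
$$E_\ve(\gamma(a))=E_*+\frac12\int\left(|\nabla\theta_a|^2-\sin^2\!\theta_a\,|\nabla\psi|^2\right).$$
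For small $t$ this is less than $E_*$, uniformly in $a$ and independently of $\ve$. Thus $c_j<E_*$.

Next, fix $c<E_*$ and an orthonormal basis $\zeta_1,\zeta_2,\dots$ of $L^2(\HH)$. There is an integer $L$ such that
\begin{equation}\label{link}
E_\ve(\phi)>c\quad\mbox{if}\quad\ve\le1/L\quad\mbox{and}\quad\int\phi_4\,\zeta_i=0\ \mbox{ for } i=1,\dots,L .
\end{equation}
If not, a weak limit of counterexamples as $L\to\infty$ would be an admissible map with $\phi_4=0$ and $E\le c$, contrary to the definition of $E_*$. For $j\ge L$, the Borsuk--Ulam theorem shows that each $\gamma\in\Gamma_j$ passes through a map satisfying these $L$ linear conditions. So $c_j\ge c$ for $j\ge L$, and $c_j\to E_*$.

For the last assertion we use the following standard theorem~\cite{ls},~\cite[Chapter~10]{gh}. Let a smooth function on a Hilbert manifold be bounded below, satisfy the Palais--Smale condition and have Fredholm Hessian at its critical points, and let its closed sublevel sets be complete up to a level above the one considered. Then its min-max value over a homotopy invariant class of maps from a closed $j$-dimensional manifold is attained at a critical point of index at most $j$.

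Choose $c\in(c_j,E_*)$. By (\ref{link}), $\mathcal R$ acts freely on $\{E_\ve<c\}$ for small $\ve$. The elements of $\Gamma_j$ with values in this set descend to a homotopy invariant class of maps from $\R P^j$ to the quotient. Lemma~4 allows us to apply the theorem on the quotient, and the proof is complete.

\medskip
It remains to let $\ve\to0$. Consider a sequence $\ve_l\to0$ and critical points $\phi^l=P+u^l$ such that
\begin{equation}\label{seq}
E_{\ve_l}(\phi^l)\le C,\qquad\mbox{index}(\phi^l)\le j .
\end{equation}
Their energies on balls of radius $2$ are uniformly bounded. So by (\ref{mono}) we have $Z(1)\le C$ and $\int_{B_\sigma(p)}e_l\le C\sigma$ for all $p$ and all $\sigma\le1$.

\begin{lem}
Assume (\ref{seq}). Let $p_l\in\HH$, and let either $\sigma_l=1$, or $\sigma_l\to0$ with $\ve_l/\sigma_l\to0$. Then a subsequence of $\psi^l(y)=\phi^l(\exp_{p_l}\sigma_ly)$ converges strongly in $W^{1,2}_{\rm loc}(\R^3)$ to a map $\psi$ into $S^3$, and the rescaled potential energies tend to zero locally. The limit is weakly harmonic, for the hyperbolic or the flat metric respectively.
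\end{lem}
\pf The $\psi^l$ solve (\ref{gl}) with parameter $\ve_l/\sigma_l$, for metrics which converge smoothly. In this proof $e_l$, $\lambda_l$, $m_l$, $F_l$ denote the rescaled quantities. Pass to a subsequence such that $\psi^l\rightharpoonup\psi$ and the densities $e_l$ converge to a Radon measure $\mu$. Then $|\psi|=1$ and $\mu(B_\sigma(y))\le C\sigma$, so $\mu$ has no atoms. The equation ${\rm div}(\psi^l\wedge\nabla\psi^l)=0$ passes to the limit, so $\psi$ is weakly harmonic.

Let $\Sigma$ be the closed set of points which have no neighborhood where the $e_l$ are uniformly bounded. Off $\Sigma$, we have $\psi^l\to\psi$ and $m_l\to1$ locally uniformly. The second equation in (\ref{gl}) then bounds $\lambda_l$ in $L^1_{\rm loc}$, so $F_l=\lambda_l(1-m_l)/4\to0$ in $L^1_{\rm loc}$. Testing the first equation with $\eta^2(\psi^l-\psi)$ gives strong convergence there. It therefore suffices to show that $\mu(\Sigma)=0$.

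By (\ref{eps}),
\begin{equation}\label{dens}
\mu(\bar B_\sigma(y))\ge\delta_0\sigma\qquad\mbox{for } y\in\Sigma \mbox{ and small } \sigma .
\end{equation}
By Vitali's covering lemma, $\Sigma$ has locally finite one-dimensional Hausdorff measure. Hence it has zero capacity in $\R^3$~\cite[Section~4.7]{eg}.

Call a point bad if, in every ball around it, all but finitely many $\psi^l$ are unstable. Negative directions in disjoint balls are $Q$-orthogonal, so there are at most $j$ bad points. Any other point has a ball in which infinitely many $\psi^l$ are stable. There (\ref{cap}) gives $\int\eta^2d\mu\le C\int|\nabla\eta|^2$, so $\mu$ vanishes on compact subsets of zero capacity. Since $\mu$ has no atoms, $\mu(\Sigma)=0$.

\begin{prop}
Assume (\ref{seq}). Then a subsequence of $\phi^l$ converges uniformly to a profile $\phi$ with trace $\chi$, and $E_{\ve_l}(\phi^l)\to E(\phi)$.
\end{prop}
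\pf We first show that $\sup_l\sup_\HH e_l<\infty$. Suppose that $e_l(p_l)\to\infty$ along a subsequence, and apply Lemma~6 with $\sigma_l=1$. The origin belongs to $\Sigma$. By (\ref{dens}) and the bound on $Z(1)$, the limit $\psi$ satisfies
$$\int_{B_\sigma}|\nabla\psi|^2\ge2\delta_0\sigma\ \mbox{ for small }\sigma,\qquad\int_0^1r\int_{S^2}|\psi_r|^2\,d\omega\,dr<\infty .$$
Take $\sigma_i\to0$. Choose $l_i$ so large that $\ve_{l_i}/\sigma_i\to0$ and $\sigma_i^{-1}\int_{B_1}|\nabla(\psi^{l_i}-\psi)|^2\to0$, and apply Lemma~6 again with the scales $\sigma_i$. By the two displayed properties, the new limit $\Psi$ is nonconstant and $\Psi_r=0$. It is thus the cone over a nonconstant weakly harmonic sphere, which is smooth by H\'elein's theorem~\cite{helein}.

Along the rescaled sequence, $m\to1$ and $\nabla m\to0$ in $L^2_{\rm loc}$. By (\ref{gl}), $\int\lambda m\,\eta^2\to\int|\nabla\Psi|^2\eta^2$. As $(2-m)^2\ge m$, formula (\ref{trace}) gives
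$$\limsup\sum_\alpha Q(\eta X_\alpha)\le\int_{\R^3}\left(3|\nabla\eta|^2-|\nabla\Psi|^2\eta^2\right).$$
By (\ref{hardy}) the right side is negative for $j+1$ functions $\eta$ with disjoint supports. This contradicts the index bound, so the $e_l$ are uniformly bounded.

It follows that $m_l\to1$ uniformly, and that a subsequence converges locally uniformly to an admissible Lipschitz map $\phi=P+u$. This map is weakly harmonic, hence smooth. By Lemma~2 it is a profile with trace $\chi$.

Next we show that $u^l\to u$ uniformly. If not, then along a subsequence $|u^l(p_l)|\ge\delta>0$ for some $p_l\to\infty$. After moving $p_l$ to the origin, $P$ tends locally to a constant, and $\phi^l$ tends to a smooth harmonic map of finite energy, which must be constant. So $u^l$ tends locally to a nonzero constant, contradicting the bound on $\|u^l\|_2$.

Finally we show that no energy is lost at infinity. The second equation in (\ref{gl}) reads
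$$-\tfrac12\ve_l^2\Delta\lambda_l+m_l\lambda_l=|\nabla\phi^l|^2 .$$
The right side is bounded in $L^2$, since it is at most $C|\nabla u^l|+2|\nabla P|^2$. Testing with $\lambda_l\in W^{1,2}$ gives $\|\lambda_l\|_2\le C$. Hence $\int F_l=\frac14\ve_l^2\|\lambda_l\|_2^2\to0$. Moreover, a subsequence of $\lambda_l$ has a weak $L^2$ limit $\lambda$, and $-\Delta u=\lambda\phi$. Because $u^l$ is bounded in $L^2$ and converges uniformly,
$$2\phi^l\cdot u^l=m_l-|P|^2+|u^l|^2\longrightarrow1-|P|^2+|u|^2=2\phi\cdot u$$
strongly in $L^2$. Therefore
$$\int|\nabla u^l|^2=\int\lambda_l\,\phi^l\cdot u^l\longrightarrow\int\lambda\,\phi\cdot u=\int|\nabla u|^2 ,$$
which proves the proposition.

\medskip\noindent{\em Proof of part (ii):}
By Lemma~5 and Proposition~1, for each $j$ there is a profile with trace $\chi$ and energy $c_j$. The numbers $c_j$ are less than $E_*$ and converge to $E_*$. So they have a strictly increasing subsequence lying above $E(\phi_0)$. This completes the proof of Theorem~1.

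\section{Generalization to other targets}
Lemmas~1--3 hold for every compact target, and they lead to an existence criterion which involves no symmetry of $N$. Let $\Theta(N)$ be the infimum of $\int_{S^2}|d\tilde\chi|^2$ over all minimizing cones $\tilde\chi(y/|y|)$ in $N$, with $\Theta(N)=\infty$ if there are none. For $p\in\HH$, let $K_p$ be the map which is constant on each geodesic ray from $p$, with the value of $\chi$ at the endpoint of the ray.

\begin{theo}
Let $\chi$ be a nonconstant harmonic sphere in a compact Riemannian manifold $N$.
\begin{itemize}
\item[(i)] If $\int|d\chi|^2<\Theta(N)$, then $\chi$ is the trace of a profile. Consequently, some smooth initial data for (\ref{wm}), constant outside a ball, develop a singularity in finite time.
\item[(ii)] If $\int|d\chi|^2\le\Theta(N)$, and in particular if $\chi$ has least energy among the nonconstant harmonic spheres in $N$, then $\chi$ is the trace of a profile if and only if none of the cones $K_p$ minimizes $E$.
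\end{itemize}
\end{theo}
\pf Let $\phi$ be a minimizer as in Lemma~3, and suppose that it has a singular point $p$. A Lorentz transformation moves $p$ to the origin without changing $\int|d\chi|^2$. Minimizers are stationary under variations of the domain, so (\ref{Z}) holds in the sense of distributions. By strong convergence of the rescalings, $Z(0^+)=\int|d\tilde\chi|^2$, where $\tilde\chi$ generates a tangent cone at $p$. Hence
$$\int_{S^2}|d\chi|^2\ge\Theta(N)+\int_0^\infty\sinh2r\int_{S^2}|\phi_r|^2\,d\omega\,dr .$$
In case (i) this is impossible, so $\phi$ is a profile. In case (ii) it forces $\phi_r=0$, that is, $\phi=K_p$. So if no cone minimizes $E$, then $\phi$ is a profile.

Conversely, let $\phi$ be any profile with trace $\chi$. It suffices to show that $E(\phi)<E(K_p)$ for every $p$, and by Lorentz invariance we may take $K_p=K$. By (\ref{P}), the difference $E(\phi)-E(K)$ is the limit of the difference of the Dirichlet energies on large balls. With $R(r)=\int_{S^2}|\phi_r|^2d\omega$, it equals
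$$\int_0^\infty\!\left(R\sinh^2r+\tfrac12\left(Z(r)-Z(\infty)\right)\right)dr=\int_0^\infty\!\left(\sinh r-r\cosh r\right)R\sinh r\,dr ,$$
where we integrated by parts and used (\ref{Z}). The last integral is negative, since $r>\tanh r$ and $R\not\equiv0$.

\medskip
By Lemma~3, $\Theta(S^n)=\infty$ for $n\ge3$. So for these targets a map $S^2\to S^n$ is the trace of a profile if and only if it is harmonic. The criterion can also be checked from curvature bounds alone.

\begin{cor}
Let $N$ be the $3$-sphere with any metric whose sectional curvatures lie in $[\delta,1]$, where $\delta>8/15$. Then equation (\ref{wm}) has a nonconstant profile, and hence smooth solutions which blow up in finite time.
\end{cor}
\pf We may assume that $\delta<1$. Let $\tilde\chi$ generate a minimizing cone. It is a branched conformal minimal immersion of area $a=\frac12\int|d\tilde\chi|^2$. Let $\nu$ be its unit normal, which is smooth across the branch points, and let $II$ be its second fundamental form. The second variation of the cone along $\eta(|y|)\nu$ is
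$$4\pi\int_0^\infty r^2\eta_r^2\,dr+J\int_0^\infty\eta^2dr,\qquad J=\int\left(|II|^2-{\rm Ric}(\nu,\nu)\right)da .$$
This is nonnegative for all $\eta\in C_c^\infty(0,\infty)$, so $J\ge-\pi$.

The Gauss equation and the Gauss--Bonnet theorem give $\int|II|^2da\le2a-8\pi$, since branch points only increase the total curvature. Also ${\rm Ric}(\nu,\nu)\ge2\delta$. Thus $2(1-\delta)a\ge7\pi$, and
$$\Theta(N)\ge\frac{7\pi}{1-\delta}.$$
Marques and Neves~\cite[Theorem~1.1]{mn} proved that a metric on $S^3$ with positive Ricci curvature and scalar curvature at least $6$ contains an embedded minimal sphere of area at most $4\pi$. By scaling, $N$ contains a nonconstant harmonic sphere $\chi$ with $\int|d\chi|^2\le8\pi/\delta$. For $\delta>8/15$ this is less than $7\pi/(1-\delta)$, and Theorem~2(i) applies.

\begin{thebibliography}{99}
\bibitem{shatah} J. Shatah, Comm. Pure Appl. Math. {\bf 41} (1988), 459.
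\bibitem{turok} N. Turok and D. Spergel, Phys. Rev. Lett. {\bf 64} (1990), 2736.
\bibitem{bizon} P. Bizo\'n, {\em Equivariant self-similar wave maps from Minkowski spacetime into 3-sphere}, Commun. Math. Phys. {\bf 215} (2000), 45.
\bibitem{ab} S. \AA minneborg and L. Bergstr\"om, Phys. Lett. B {\bf 362} (1995), 39.
\bibitem{bct} P. Bizo\'n, T. Chmaj and Z. Tabor, Nonlinearity {\bf 13} (2000), 1411.
\bibitem{don} R. Donninger, Comm. Pure Appl. Math. {\bf 64} (2011), 1095.
\bibitem{cdx} O. Costin, R. Donninger and X. Xia, Nonlinearity {\bf 29} (2016), 2451.
\bibitem{wkd} M. Weissenbacher, H. Koch and R. Donninger, {\em Mode stability of blow-up for wave maps in the absence of symmetry}, arXiv:2503.02632.
\bibitem{dm} R. Donninger and F. Moscatelli, {\em Blowup stability of wave maps without symmetry}, arXiv:2601.19516.
\bibitem{stz} J. Shatah and A. S. Tahvildar-Zadeh, Comm. Pure Appl. Math. {\bf 47} (1994), 719.
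\bibitem{csz} T. Cazenave, J. Shatah and A. S. Tahvildar-Zadeh, Ann. Inst. H. Poincar\'e Phys. Th\'eor. {\bf 68} (1998), 315.
\bibitem{germain} P. Germain, {\em On the existence of smooth self-similar blow-up profiles for the wave-map equation}, Comm. Pure Appl. Math. {\bf 62} (2009), 706.
\bibitem{berard} V. B\'erard, C. R. Math. Acad. Sci. Paris {\bf 346} (2008), 985.
\bibitem{cw} K. Corlette and R. M. Wald, Commun. Math. Phys. {\bf 215} (2001), 591.
\bibitem{ks} M. Karpukhin and D. Stern, {\em Existence of harmonic maps and eigenvalue optimization in higher dimensions}, Invent. Math. {\bf 236} (2024), 713.
\bibitem{dl} A. Deruelle and T. Lamm, {\em Existence of expanders of the harmonic map flow}, Ann. Sci. \'Ec. Norm. Sup\'er. {\bf 54} (2021).
\bibitem{almgren} F. J. Almgren, Ann. of Math. {\bf 84} (1966), 277.
\bibitem{calabi} E. Calabi, J. Differential Geom. {\bf 1} (1967), 111.
\bibitem{su1} R. Schoen and K. Uhlenbeck, J. Differential Geom. {\bf 17} (1982), 307.
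\bibitem{luck} S. Luckhaus, Indiana Univ. Math. J. {\bf 37} (1988), 349.
\bibitem{su2} R. Schoen and K. Uhlenbeck, Invent. Math. {\bf 78} (1984), 89.
\bibitem{ss} E. Sandier and I. Shafrir, Calc. Var. Partial Differential Equations {\bf 2} (1994), 113.
\bibitem{cs} Y. Chen and M. Struwe, Math. Z. {\bf 201} (1989), 83.
\bibitem{ls} A. C. Lazer and S. Solimini, Nonlinear Anal. {\bf 12} (1988), 761.
\bibitem{gh} N. Ghoussoub, {\em Duality and Perturbation Methods in Critical Point Theory}, Cambridge University Press, 1993.
\bibitem{eg} L. C. Evans and R. F. Gariepy, {\em Measure Theory and Fine Properties of Functions}, CRC Press, 1992.
\bibitem{helein} F. H\'elein, C. R. Acad. Sci. Paris S\'er. I {\bf 311} (1990), 519.
\bibitem{mn} F. C. Marques and A. Neves, {\em Rigidity of min-max minimal spheres in three-manifolds}, Duke Math. J. {\bf 161} (2012), 2725.
\end{thebibliography}

\end{document}
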